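\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\dbarstar}{\overline{\partial}^{\star}}
\newcommand{\nbar}{\overline\nabla}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lcap}{\operatorname{cap}}
\newcommand{\dom}{\operatorname{Dom}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cc}{\mathcal{C}^{\infty}_{c}}

\begin{document}

\title{The closed range property for the $\dbar$-operator on pseudoconvex domains}
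\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$\dbar$, closed range, compactness of the $\dbar$-Neumann operator, capacity inradius, holomorphic vector fields}

\begin{abstract}
Let $\Omega\subset\C^n$ be a pseudoconvex open set, bounded or not, with arbitrary boundary. We prove that $\dbar$ fails to have closed range in $L^2(\Omega)$ exactly when $\Omega$ carries almost complete holomorphic vector fields. These are fields whose mass can be spread, almost entirely and without compression, over complex curves which follow the field and have small Dirichlet energy. On every form level, this yields a capacity inradius which is comparable to the closed range constant, up to factors depending only on $n$. The same capacity characterizes compactness of the $\dbar$-Neumann operator on all bounded pseudoconvex open sets.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines the pseudoconvex open sets in $\C^n$ on which the $\dbar$-operator has closed range in $L^2$, and the bounded ones on which the $\dbar$-Neumann operator is compact. Both questions turn out to be decided by potential theory on Riemann surfaces mapped into the set, provided that one keeps track of the volume these surfaces fill.

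Let $\Omega\subset\C^n$ be open and $1\le q\le n$. The maximal extension of $\dbar$, acting from $L^2_{0,q-1}(\Omega)$ to $L^2_{0,q}(\Omega)$, has closed range precisely if
\begin{equation}\label{I:CR}
\|u\|\le C\|\dbar u\|\qquad\forall\;u\in\dom(\dbar)\cap(\ker\dbar)^\perp
\end{equation}
for some $C$. We write $\mathfrak C_q(\Omega)\in(0,\infty]$ for the best constant. For pseudoconvex $\Omega$, inequality \eqref{I:CR} is equivalent to the existence of a bounded $\dbar$-Neumann operator $N_q$, and the case $q=1$ implies all others; see Section~\ref{SS:dbar}.

For $n=1$, Gallagher, Lebl and Ramachandran \cite{GLR} proved that \eqref{I:CR} is equivalent to each of the following: the Poincar\'e--Dirichlet inequality, the finiteness of an inradius defined through logarithmic capacity, and the existence of a bounded function whose Laplacian has a positive lower bound. They point to higher dimensions as the unresolved case. There, the analogue of the last condition is still sufficient by H\"ormander's work \cite{Hor65}. Herbig and McNeal \cite{HM} found more general sufficient conditions, and Harrington and Raich \cite{HR} treat weighted spaces.

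The situation for compactness of $N_q$ is similar. Catlin's property $(P)$ \cite{Cat} and McNeal's property $(\tilde P)$ \cite{McN} are sufficient, and so are certain conditions on complex tangential flows in the boundary \cite{Str04,MS}. Characterizations are known for convex domains \cite{FS98}, for smooth complete Hartogs domains in $\C^2$ \cite{CF}, and for domains of bounded intrinsic geometry \cite{Zim}. The expected general answers have recently been disproved. Wang, Yuan and Zhang \cite{WYZ} constructed a smooth pseudoconvex domain in $\C^3$ with compact $N_1$ and an analytic disc in its boundary, so that $(\tilde P)$ is not necessary. Yuan \cite{Yuan} showed that $(P)$ is not necessary for smooth domains in $\C^2$.

\medskip

The model for the failure of \eqref{I:CR} is $\C\times\mathbb D$. It is not the presence of a complex line that matters here, as Example~\ref{Ex:gauss} will show. What matters is that the lines are the orbits of a holomorphic vector field and fill up volume. We now make this quantitative.

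A \emph{weighted curve} in $\Omega$ is a triple $(\Sigma,\Phi,u)$. Here $\Sigma$ is a Riemann surface, possibly disconnected, with a locally biholomorphic map $\tau:\Sigma\to\C$, the map $\Phi:\Sigma\to\Omega$ is holomorphic, and $u\in\Cc(\Sigma)$ is real. We think of $\tau$ as complex time. The area element $dA$, the gradient $\nabla u$ and the velocity $\Phi'=d\Phi/d\tau$ all refer to this coordinate. To localize, we use \emph{weights of scale $R$}. These are positive functions $\chi$ on $\C^n$ such that $\log\chi$ is Lipschitz with constant $1/R$, for instance $e^{-|z-a|/R}$.

\begin{definition}\label{D:cap}
A \emph{$\chi$-flow} is a sequence of weighted curves $(\Sigma_\nu,\Phi_\nu,u_\nu)$, with all $\Phi_\nu(\supp u_\nu)$ in one compact subset of $\Omega$, such that
\begin{equation}\label{E:incompressible}
(\Phi_\nu)_*(u_\nu^2\,dA)\longrightarrow m\,dV\quad\text{weakly, with }0\le m\le\chi^2 .
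\end{equation}
Let $X:\Omega\to\C^n$ be continuous with $\chi X\in L^2(\Omega)$. The \emph{energy} of the flow and its \emph{deviation} from $X$ are
\begin{align*}
\mathfrak e&=\limsup_{\nu\to\infty}\int_{\Sigma_\nu}|\nabla u_\nu|^2\,dA,\\
\mathfrak d(X)&=\limsup_{\nu\to\infty}\int_{\Sigma_\nu}u_\nu^2\,|\Phi_\nu'-X\circ\Phi_\nu|^2\,dA+\int_\Omega(\chi^2-m)|X|^2\,dV .
\end{align*}
The \emph{capacity} of $X$ at scale $R$ is
$$\lcap_R(X,\chi)=\inf\left\{R^2\mathfrak e+\mathfrak d(X)\right\},$$
the infimum being taken over all $\chi$-flows.
\end{definition}

Condition \eqref{E:incompressible} says that the curves do not compress volume. The zero flow gives $\lcap_R(X,\chi)\le\|\chi X\|^2$. The capacity is much smaller than this if most of the mass of $X$ is carried by curves which nearly follow $X$ and violate the Poincar\'e--Dirichlet inequality with constant $R$. For $n=1$, $X=1$ and $\Phi_\nu=\mathrm{id}_\Omega$, the quantity to be minimized is $\int_\Omega(R^2|\nabla u|^2+\chi^2-u^2)$, with $u\in\Cc(\Omega)$ and $|u|\le\chi$. This is a localized capacity of the complement of $\Omega$.

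Let $\mathcal O_q(\Omega)$ be the space of $(0,q)$-forms $f=\sum'f_J\,d\bar z_J$ with holomorphic coefficients. A $(0,q)$-form determines the vector fields $f_K=(f_{1K},\dots,f_{nK})$, where $K$ is an increasing multi-index of length $q-1$. We put $\lcap_R(f,\chi)=\sum_K'\lcap_R(f_K,\chi)$. For $q=1$, $f$ is just one vector field. The \emph{capacity inradius} of $\Omega$ on the form level $q$ is
\begin{multline*}
\rho_q(\Omega)=\sup\bigl\{R>0:\ \lcap_R(f,\chi)<\tfrac12\|\chi f\|^2<\infty\\
\text{for some }f\in\mathcal O_q(\Omega)\text{ and some weight }\chi\text{ of scale }R\bigr\}.
\end{multline*}

\begin{theorem}\label{T:main}
For a nonempty pseudoconvex open set $\Omega\subset\C^n$ and $1\le q\le n$, the following statements are equivalent.
\begin{itemize}
\item[(1)] $\dbar$ has closed range in $L^2_{0,q}(\Omega)$.
\item[(2)] There are $R,c>0$ such that $\lcap_R(f,\chi)\ge c\|\chi f\|^2$ for all weights $\chi$ of scale $R$ and all $f\in\mathcal O_q(\Omega)$ with $\chi f\in L^2$.
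\item[(3)] $\rho_q(\Omega)<\infty$.
\end{itemize}
Moreover, there is a constant $C_n$, depending only on $n$, such that
\begin{equation}\label{E:twosided}
C_n^{-1}\rho_q(\Omega)\le\mathfrak C_q(\Omega)\le C_n\,\rho_q(\Omega).
\end{equation}
\end{theorem}

Compactness corresponds to the vanishing of this inradius at the boundary.

\begin{theorem}\label{T:compact}
For a bounded pseudoconvex open set $\Omega\subset\C^n$ and $1\le q\le n$, the following statements are equivalent.
\begin{itemize}
\item[(1)] $N_q$ is compact.
\item[(2)] For every $R>0$ one has $\liminf_k\lcap_R(f_k,\chi_k)\ge1$, whenever the $\chi_k$ are weights of scale $R$, $f_k\in\mathcal O_q(\Omega)$, $\|\chi_kf_k\|=1$, and $\chi_kf_k\to0$ weakly.
\end{itemize}
For $q=1$ they are also equivalent to the following statement.
\begin{itemize}
\item[(3)] For every $R>0$ one has $\lcap_R(X_k,1)\to1$, whenever the $X_k$ are holomorphic vector fields with $\|X_k\|=1$ which tend to $0$ locally uniformly.
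\end{itemize}
\end{theorem}

In Theorem~\ref{T:main}, ``(3)$\Rightarrow$(2)'' holds by definition. The implication ``(1)$\Rightarrow$(3)'' is an integration by parts along the curves. It is a general form of the arguments by which boundary discs obstruct compactness in \cite{FS98,SS}. The substance of both theorems is the converse, which produces holomorphic curves, with control of their direction and density, from the mere failure of an estimate.

Unlike its planar counterpart, our condition quantifies over holomorphic vector fields. Example~\ref{Ex:gauss} and the domain in \cite{WYZ} show that it is not enough to ask whether there are bad curves, or bounded functions with large Hessian. The curves we construct are approximate orbits. We do not know whether exact orbits would suffice.

Several ideas in the proof come from elsewhere. The duality between positive currents and $1$-forms goes back to Sullivan \cite{Sul} and Harvey--Lawson \cite{HL}. The use of a Monge--Amp\`ere equation together with the Cauchy--Schwarz inequality in Lemma~\ref{L:MA} is adapted from Chiose \cite{Chi} and Popovici \cite{Pop}. Duval and Sibony \cite{DS} approximated positive currents by averages of discs. We need control of the Dirichlet energy instead, and obtain it from polyhedral surfaces with prescribed tangent planes, in the spirit of Burago--Ivanov \cite{BI}, after a lift modeled on Maharam's extension \cite{Mah}.

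Section~\ref{S:prelims} collects the $L^2$-theory we need, the first properties of the capacity, and an example. Sections~\ref{S:nec} and~\ref{S:suff} prove ``(1)$\Rightarrow$(3)'' and ``(2)$\Rightarrow$(1)'' of Theorem~\ref{T:main}, each with one half of \eqref{E:twosided}. Theorem~\ref{T:compact} is proved in Section~\ref{S:compact}.

\section{Preliminaries}\label{S:prelims}

From now on $\Omega$ is pseudoconvex. Unless we say otherwise, $C$ denotes a constant depending only on $n$.

\subsection{The $\dbar$-operator on pseudoconvex open sets}\label{SS:dbar}

The norm of a form is $\|\alpha\|^2=\sum'\int|\alpha_J|^2dV$, and $|\nbar\alpha|^2=\sum_J'\sum_j|\dbar_j\alpha_J|^2$, where $\partial_j=\partial/\partial z_j$ and $\dbar_j=\partial/\partial\bar z_j$. We identify a vector field $v$ with the form $\sum v_j\,d\bar z_j$. Then $\dbarstar v=-\dv v$, with $\dv v=\sum\partial_jv_j$. Let $\mathcal D_q(\Omega)$ be the space of $(0,q)$-forms in $\dom(\dbar)\cap\dom(\dbarstar)$, and set
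$$Q(\alpha)=\|\dbar\alpha\|^2+\|\dbarstar\alpha\|^2,\qquad \lambda_q=\inf\{Q(\alpha):\alpha\in\mathcal D_q(\Omega),\ \|\alpha\|=1\}.$$
The self-adjoint operator associated to $Q$ is $\Box_q$. It has a bounded inverse $N_q$ iff $\lambda_q>0$. We write $P$ for the orthogonal projection onto $\ker\dbar$.

We use the following standard facts. The space $(\ker\dbar)^\perp$ lies in $\ker\dbarstar$. Multiplication by a bounded Lipschitz function preserves $\mathcal D_q(\Omega)$. Smooth, compactly supported forms are dense in $\dom(\dbarstar)$ for its graph norm \cite[Proposition~2.3]{Str10}. On a smoothly bounded, bounded open set, the forms in $\mathcal D_q$ which are smooth up to the boundary are dense in $\mathcal D_q$. This last fact also holds if norms are taken with respect to a Hermitian metric and a volume form that are smooth up to the boundary \cite[Propositions~1.2.4 and~2.1.1]{Hor65}.

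\begin{lemma}\label{L:MKH}
If $\alpha\in\mathcal D_q(\Omega)$, then every $\alpha_K$ lies in $\mathcal D_1(\Omega)$, and
$$\|\nbar\alpha\|^2\le Q(\alpha),\qquad {\sum_K}'Q(\alpha_K)\le q\,Q(\alpha).$$
\end{lemma}

\begin{proof}
On a bounded pseudoconvex set with smooth boundary and Levi form $\mathcal L\ge0$, this follows by density from the Morrey--Kohn--H\"ormander identity \cite[Chapter~2]{Str10},
\begin{equation}\label{E:MKH}
Q(\alpha)=\|\nbar\alpha\|^2+{\sum_K}'\int_{b\Omega}\mathcal L(\alpha_K).
\end{equation}
In general, exhaust $\Omega$ by such sets $\Omega_\nu$, with projections $P_\nu$. For a smooth form $\gamma$ with compact support and large $\nu$, put $\alpha_\nu=P_\nu\gamma+(I-P_\nu)\alpha\in\mathcal D_q(\Omega_\nu)$. Then $\dbar\alpha_\nu=\dbar\alpha$ and $\dbarstar\alpha_\nu=\dbarstar\gamma$ on $\Omega_\nu$. The subspaces of forms in $L^2(\Omega)$ that are closed on $\Omega_\nu$ decrease to $\ker\dbar$. Hence $\alpha_\nu$, extended by zero, tends to $P\gamma+(I-P)\alpha$.

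Let $\gamma\to\alpha$ in the graph norm of $\dbarstar$. A diagonal sequence then satisfies $\alpha_\nu\to\alpha$ and $Q(\alpha_\nu)\to Q(\alpha)$. Extension by zero preserves $\dom(\dbarstar)$, so the claims pass to the weak limit.
\end{proof}

Since $\sum'\|\alpha_K\|^2=q\|\alpha\|^2$, the lemma gives $\lambda_q\ge\lambda_1$.

\begin{proposition}\label{P:gap}
$\mathfrak C_q(\Omega)\le\lambda_q^{-1/2}\le C\,\mathfrak C_q(\Omega)$.
\end{proposition}

\begin{proof}
The first inequality is \cite[Theorem~1.1.1]{Hor65}. For the second, let $\beta\in\mathcal D_q(\Omega)$ with $\|\beta\|=1$ and $Q(\beta)\le t^2$, $t>0$. Choose $J=(j,K)$ with $\|\beta_J\|^2\ge2^{-n}$. Put $s=2^{n+1}t$, $e=\exp(2is\re z_j)$ and $u=e\beta_J\,d\bar z_K$. By Lemma~\ref{L:MKH}, $\dbar u$ differs from $ise\beta_J\,d\bar z_J$ by a form of norm at most $t$. Therefore
$$t=2^{-n}s-t\le|(\dbar u,e\beta)|=|(u-Pu,\dbarstar(e\beta))|\le\mathfrak C_q(\Omega)(s+t)^2 .$$
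This gives $1/t\le C\,\mathfrak C_q(\Omega)$.
\end{proof}

\subsection{Positive matrix measures and their energy}\label{SS:energy}

For Hermitian matrices $a$ and $T$, write $a\cdot T=\sum a_{jk}T_{jk}$ and $a(\xi)=a\cdot(\xi\otimes\bar\xi)=\sum a_{jk}\xi_j\bar\xi_k$. A \emph{positive matrix measure} is a Radon measure on $\C^n$ with values in the positive semidefinite matrices. Mostly the indices run through $0,\dots,n$, where $0$ stands for $z_0=\tau$.

For $\eta=(\eta_0,\eta')\in\Cc(\C^n,\C^{n+1})$, put $\eta(\xi)=\sum\eta_j\xi_j$ and
$$\Theta_\eta(\xi)=2\re\sum_{j,k}\dbar_k\eta_j\,\xi_j\bar\xi_k-|\eta(\xi)|^2,$$
with $\dbar_0\eta_j=0$. The same formula defines $\Theta_{\eta'}$ on $\C^n$, for any smooth $\eta'=(\eta_1,\dots,\eta_n)$. The Hermitian form $\Theta_\eta$ is concave in $\eta$. The \emph{energy} of a positive matrix measure $T$ is
$$E(T)=\sup_\eta\int\Theta_\eta\cdot T .$$
It is convex and translation invariant, so mollification does not increase it.

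The \emph{measure of a weighted curve} is $\Phi_*(u^2\,\xi\otimes\bar\xi\,dA)$, with $\xi=(1,\Phi')$. If $h=(\eta\circ\Phi)(\xi)$, then $\Theta_\eta(\xi)=2\re h_{\bar\tau}-|h|^2$ on $\Sigma$. Integration by parts gives
\begin{equation}\label{E:curveHardy}
\int_\Sigma u^2\,\Theta_\eta(\xi)\,dA=\int_\Sigma\left(-4\re(uh\,u_{\bar\tau})-u^2|h|^2\right)dA\le\int_\Sigma|\nabla u|^2\,dA .
\end{equation}

\subsection{First properties of the capacity}

We write $H_\psi=(\partial_j\dbar_k\psi)$ for the complex Hessian.

\begin{proposition}\label{P:basic}
The capacity has the following properties.
\begin{itemize}
\item[(a)] Continuity: $\bigl|\lcap_R(X,\chi)^{1/2}-\lcap_R(Y,\chi)^{1/2}\bigr|\le\|\chi(X-Y)\|$.
\item[(b)] Scaling: $\lcap_R(X,c\chi)=c^2\lcap_R(X,\chi)$ for $c>0$. Also, $\lcap_R(X,\chi)$ equals $R^{2n}\lcap_1(X(R\,\cdot),\chi(R\,\cdot))$, the latter taken in $R^{-1}\Omega$.
\item[(c)] Lower bound: let $V\ge0$ be continuous on $\Omega$. Suppose that all weighted curves satisfy $\int u^2(V\circ\Phi)|\Phi'|^2dA\le\int|\nabla u|^2dA$. Then
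$$\lcap_R(X,\chi)\ge\int_\Omega\frac{R^2V}{1+R^2V}\,\chi^2|X|^2 .$$
\end{itemize}
The hypothesis of (c) holds if $H_\psi\ge V I$ for some $\psi\in\mathcal C^2(\Omega)$ with $0\le\psi\le1$.
\end{proposition}

\begin{proof}
For a fixed flow, $\int u_\nu^2\,|X-Y|^2\circ\Phi_\nu\,dA\to\int m|X-Y|^2$. So Minkowski's inequality gives $\mathfrak d(X)^{1/2}\le\mathfrak d(Y)^{1/2}+\|\chi(X-Y)\|$, and (a) follows. For (b), replace $u$ by $cu$, respectively $(\tau,\Phi,u)$ by $(\tau/R,\Phi/R,R^{1-n}u)$. Part (c) follows from
$$R^2V|\xi|^2+|\xi-X|^2\ge\frac{R^2V}{1+R^2V}|X|^2,\qquad\xi\in\C^n.$$
For the last claim, take $\eta_0=0$ and $\eta_j=\frac12\partial_je^\psi$. Then $\Theta_{\eta'}\ge H_\psi$, and the computation \eqref{E:curveHardy} applies.
\end{proof}

Through (c), the theorems contain the classical sufficient conditions for $q=1$. They also show that $V$ only needs to be large on a set which carries a fixed part of the mass of holomorphic functions.

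\begin{example}\label{Ex:gauss}
Let $p(z,w)=|w|^2e^{2|z|^2}$ and $\Omega=\{p<1\}\subset\C^2$. This domain contains the line $\{w=0\}$. So it has no bounded strictly plurisubharmonic function, and the Poincar\'e--Dirichlet inequality fails on one of its curves.

The function $\psi=(p+|w|^2)/2$ satisfies $0\le\psi\le1$ and $H_\psi\ge\frac p2I$. On each disc $\Omega\cap\{z=\mathrm{const}\}$, power series show that $\int p|h|^2\ge\frac12\int|h|^2$ for holomorphic $h$. If $\chi$ has scale $1$, then $\chi^2$ varies on such a disc by a factor of at most $e^4$. By (c), every holomorphic $X$ with $\chi X\in L^2$ satisfies $\lcap_1(X,\chi)\ge\frac16e^{-4}\|\chi X\|^2$. Hence $\dbar$ has closed range on $\Omega$.
\end{example}

\section{Proof of ``(1)$\Rightarrow$(3)'' of Theorem \ref{T:main}}\label{S:nec}

\begin{lemma}\label{L:test}
Suppose $\lambda_q>0$. Let $\chi$ be a weight of scale $R$ and $f\in\mathcal O_q(\Omega)$, and assume that $\alpha=\chi f$ has norm $1$. Let $g=\dbarstar N_q\alpha$ be the minimal solution of $\dbar g=P\alpha$. Then
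\begin{equation}\label{E:test}
\|P\alpha\|^2\le\lcap_R(f,\chi)^{1/2}\Bigl(1+\frac{2\|g\|}R\Bigr)+\sqrt q\,\frac{\|g\|}R .
\end{equation}
\end{lemma}

\begin{proof}
Let $h\in\mathcal C^\infty(\Omega)$ with $\chi h,\chi\dbar h\in L^2$. On a weighted curve,
$$\Bigl|\int u^2\sum_j(\dbar_jh\circ\Phi)\,\overline{\Phi_j'}\,dA\Bigr|=\Bigl|2\int u\,u_{\bar\tau}\,(h\circ\Phi)\,dA\Bigr|\le\Bigl(\int|\nabla u|^2\Bigr)^{\frac12}\Bigl(\int u^2|h\circ\Phi|^2\Bigr)^{\frac12}.$$
Given a $\chi$-flow and a field $X$, split $\chi^2$ as $m+(\chi^2-m)$, and split $X\circ\Phi_\nu$ as $\Phi_\nu'+(X\circ\Phi_\nu-\Phi_\nu')$. By \eqref{E:incompressible} and the Cauchy--Schwarz inequality,
$$|(\chi\dbar h,\chi X)|\le\mathfrak e^{1/2}\|\chi h\|+\mathfrak d(X)^{1/2}\|\chi\dbar h\| .$$
Mollifying with a locally finite partition of unity removes the smoothness assumption on $h$. Take $h=g_K/\chi$ and $X=f_K$. Since $\chi\dbar h=\dbar g_K-g_K\dbar\log\chi$, we get
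$$|(\dbar g_K,\alpha_K)|\le\lcap_R(f_K,\chi)^{1/2}\Bigl(\|\dbar g_K\|+\frac{2\|g_K\|}R\Bigr)+\frac{\|g_K\|\,\|\alpha_K\|}R .$$
Now $\|P\alpha\|^2=(\dbar g,\alpha)=\sum'(\dbar g_K,\alpha_K)$. Moreover $\sum'\|\dbar g_K\|^2\le\|\dbar g\|^2\le1$. This is clear for $q=1$. For $q\ge2$ it follows from Lemma~\ref{L:MKH}, because $\dbarstar g=0$. Summation over $K$ gives \eqref{E:test}.
\end{proof}

\begin{proposition}\label{P:nec}
$\rho_q(\Omega)\le20\sqrt n\,\lambda_q^{-1/2}$.
\end{proposition}

\begin{proof}
Assume $\lambda_q>0$, use the notation of the lemma, and put $x=1/(R\sqrt{\lambda_q})$. Then $\|g\|/R\le x$. As $\dbar\alpha=\dbar\log\chi\wedge\alpha$, we have
\begin{equation}\label{E:rest}
Q(\alpha-P\alpha)=\|\dbar\alpha\|^2\le R^{-2},
\end{equation}
and so $\|P\alpha\|^2\ge1-x^2$. By \eqref{E:test},
$$\lcap_R(f,\chi)^{1/2}\ge\frac{1-x^2-\sqrt n\,x}{1+2x}.$$
The right side exceeds $1/\sqrt2$ when $x\le1/(20\sqrt n)$.
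\end{proof}

Together with Proposition~\ref{P:gap}, this proves ``(1)$\Rightarrow$(3)'' and the first half of \eqref{E:twosided}.

\section{Proof of ``(2)$\Rightarrow$(1)'' of Theorem \ref{T:main}}\label{S:suff}

We first show that positive matrix measures of finite energy come from curves. It then remains to find such a measure close to $(\chi,Y)\otimes\overline{(\chi,Y)}\,dV$, for a field $Y$ with small $Q(Y)$. This measure itself will not do, since $Y$ need not be tangent to any complex curves. We argue by duality, and correct $Y$ separately for each test form $\eta$.

\subsection{From measures to curves}

\begin{proposition}\label{P:curves}
Let $T$ be a positive matrix measure with compact support in $\Omega$ and $E(T)<\infty$. Then there are weighted curves $(\Sigma_\nu,\Phi_\nu,u_\nu)$, with all $\Phi_\nu(\supp u_\nu)$ in one compact subset of $\Omega$, whose measures converge weakly to $T$ and which satisfy $\limsup\int|\nabla u_\nu|^2dA\le E(T)$.
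\end{proposition}

We use Federer's approximation theorem \cite[4.2.24]{Fed}. It states that a compactly supported real normal current $S$ in Euclidean space is the flat limit of real polyhedral chains $S_l$, supported in a given neighborhood of $\supp S$, with $\mathbf M(S_l)+\mathbf M(\partial S_l)\to\mathbf M(S)+\mathbf M(\partial S)$. Here $\mathbf M$ is the mass.

\begin{proof}
Fix $\theta\in\Cc(\Omega)$ with $0\le\theta\le1$ and $\theta=1$ near $\supp T$. After mollifying, we may assume that $T$ has a smooth density. Fix finitely many smooth Hermitian matrix functions $a$ on $\C^n$, the identity among them. By a diagonal argument it suffices to find one weighted curve, supported close to $\supp\theta$, whose measure nearly agrees with $T$ on these $a$, and for which $\int|\nabla u|^2$ exceeds $E(T)$ by as little as we wish. The parameters $\epsilon,r,\delta$ (small) and $l,M$ (large) below are chosen in this order.

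\smallskip
\emph{Step 1: a closed current.} Put $W=T+\epsilon I$. Since $\int\Theta_\eta\cdot I\,dV\le0$, we have $E(W)\le E(T)$. Define smooth, compactly supported functions $d_j$ and $b_j$, $0\le j\le n$, by
$$d_j=\sum_k\dbar_kW_{jk}=\sum_kW_{jk}\bar b_k .$$
Testing with $\eta=-b$ and integrating by parts gives $\int_{\C^n}W(b)\le E(T)$.

Regard $W$ and $b$ as functions on $\C^{n+1}\times\R$, with coordinates $(z_0,z,s)$, which depend only on $z$. Put $Z_j=\partial_j+b_j\partial_s$ and consider the real $2$-current
$$S=-2i\,e^{-s}\sum_{j,k}W_{jk}\,Z_j\wedge\bar Z_k\;dV .$$
It is closed, because its density is divergence free. Indeed, up to the factor $-2ie^{-s}$, the $\partial_j$-component of the divergence is $\sum_k\dbar_kW_{jk}-d_j=0$. The $\partial_s$-component is $\sum\dbar_k\bar d_k-\sum\partial_jd_j$, which vanishes since $\sum\partial_j\dbar_kW_{jk}$ is real.

Give $\C^{n+1}\times\R$ the Euclidean metric $|dz_0|^2+|dz|^2+\delta^2ds^2$, with $\delta\le1$, and let $\omega=\frac i2\sum_{j=0}^ndz_j\wedge d\bar z_j$. At each point, write $W$ as a sum of matrices $\xi\otimes\bar\xi$. Each of them contributes to $e^sS$ the simple vector $(\xi,2\re b(\xi))\wedge(i\xi,2\re b(i\xi))$. On it $\omega$ has the value $|\xi|^2$, and its area is at most $|\xi|^2+2\delta^2|b(\xi)|^2$. So the mass measure $\|S\|$ satisfies
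\begin{equation}\label{E:excess}
\|S\|-S\llcorner\omega\le2\delta^2\,W(b)\,e^{-s}dV,\qquad S\llcorner\omega=(\tr W)\,e^{-s}dV .
\end{equation}

Choose real $\kappa_1\in\Cc(\C)$ and $\kappa_2\in\Cc(\R)$ with $\int\kappa_i^2=1$ and $\int|\nabla\kappa_i|^2\le\epsilon$. Set
$$U=\kappa_1(z_0)\,\theta(z)\,\kappa_2(s)\,e^{s/2},$$
and let $O$ be a bounded open neighborhood of $\supp U$. By the Poincar\'e lemma, $S$ is the boundary of a smooth $3$-current. Cutting that current off, we obtain a smooth, compactly supported cycle $S'$ which equals $S$ near $\overline O$.

\smallskip
\emph{Step 2: nearly holomorphic surfaces.} Apply Federer's theorem to $S'$. By lower semicontinuity of the mass, $\mathbf M(S_l)\to\mathbf M(S')$ and $\mathbf M(\partial S_l)\to0$. Make the coefficients rational and subtract a cone over $\partial S_l$. We may thus assume that $N_lS_l$ is an integral polyhedral cycle for some integer $N_l\ge1$. Convergence of the masses implies $\|S_l\|\to\|S'\|$ weakly.

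Write $N_lS_l$ as a sum of oriented triangles of a simplicial complex, with repetition and without cancellation. Each edge occurs equally often with either orientation, so the triangles can be glued in pairs along their edges. The result is a closed, oriented, piecewise flat surface, hence a compact Riemann surface $\Gamma$, possibly disconnected. It comes with a map $F=(\Psi,s):\Gamma\to\C^{n+1}\times\R$ which is isometric on each triangle. In a conformal coordinate $\zeta$ at a vertex, $|\nabla F|=O(|\zeta|^{c-1})$ for some $c>0$. So $F\in W^{1,p}$ for some $p>2$.

All integrals over $\Gamma$ below are conformally invariant, and we compute them in local coordinates. Since $F$ is conformal, its area density is $|\Psi_\zeta|^2+|\Psi_{\bar\zeta}|^2+\frac12\delta^2|\nabla s|^2$. The density of $\Psi^*\omega$ is $|\Psi_\zeta|^2-|\Psi_{\bar\zeta}|^2$. Therefore
$$N_l^{-1}F_*\Bigl(\bigl(2|\Psi_{\bar\zeta}|^2+\tfrac12\delta^2|\nabla s|^2\bigr)dA\Bigr)=\|S_l\|-S_l\llcorner\omega\longrightarrow\|S'\|-S'\llcorner\omega .$$
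Put $G=F^{-1}(O)$. By \eqref{E:excess},
\begin{equation}\label{E:almostholo}
\limsup_l N_l^{-1}\int_G|\Psi_{\bar\zeta}|^2\le C_\epsilon\delta^2 .
\end{equation}
For the same reason, weak limits on $O$ of $N_l^{-1}F_*(|\nabla s|^2dA)$ are at most $4W(b)e^{-s}dV$. Weak limits of $N_l^{-1}F_*(|\nabla\Psi|^2dA)$ are at most $2\|S\|$ there. Now $\int(\kappa_2'+\kappa_2/2)^2\le\frac14+\epsilon$, while $W=\epsilon I$ and $b=0$ on $\supp\nabla\theta$. The chain rule and Minkowski's inequality give
\begin{equation}\label{E:energyU}
\limsup_l\Bigl(N_l^{-1}\int_\Gamma|\nabla(U\circ F)|^2\Bigr)^{1/2}\le\bigl((1+4\epsilon)E(T)\bigr)^{1/2}+C_{T,\theta}\sqrt\epsilon .
\end{equation}
Finally, apply $S_l$ to the form $U^2\frac i2\sum a_{jk}\,dz_j\wedge d\bar z_k$. With \eqref{E:almostholo} this shows that, for any fixed smooth $a$ and as $l\to\infty$,
\begin{equation}\label{E:measureU}
N_l^{-1}\int_\Gamma(U\circ F)^2\,(a\circ\Psi)(\Psi_\zeta)=\int_{\C^n}\theta^2\,a\cdot W+O(\delta^2)+o(1).
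\end{equation}

\smallskip
\emph{Step 3: holomorphic surfaces.} Let $h$ be the $\C^{n+1}$-valued $(0,1)$-form on $\Gamma$ which equals $\dbar\Psi$ on $G$ and $0$ elsewhere. The Hodge decomposition gives $h=\dbar g+h_1$, with $g\in W^{1,p}$ and $h_1$ antiholomorphic. The form $\gamma=dg+h_1$ is closed and has $(0,1)$-part $h$. Its $(1,0)$-part satisfies $\|\partial g\|=\|\dbar g\|\le\|h\|$. So \eqref{E:almostholo} bounds $N_l^{-1}\|\gamma\|^2$ as well.

On each component of $\Gamma$, pass to the covering whose group is the first homology group $\Z^d$. Call the union of these coverings $\tilde\Gamma$. There $\gamma$ has a continuous primitive $B$, and $\Psi-B$ is holomorphic on the preimage $\tilde G$ of $G$. Integrating a dual basis of closed $1$-forms gives, on each component, a smooth proper map $A$ to $\R^d$ with $A\circ k=A+k$ for $k\in\Z^d$. Put
$$\phi=\prod_{i=1}^dM^{-1/2}\cos\Bigl(\frac{\pi A_i}{2M}\Bigr)\mathbf 1_{\{|A_i|\le M\}},$$
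where $M$ is a positive integer. This function has compact support, $\sum_k(\phi\circ k)^2=1$, and $\sum_k|\nabla(\phi\circ k)|^2=O(M^{-2})$.

Choose a real $\kappa\in\Cc(\C^{n+1})$, supported in $\{|x|<r\}$, with $\int\kappa^2=1$. For $x\in\C^{n+1}$ define on $\tilde G$
$$\Psi_x=\Psi-B+x,\qquad u_x=N_l^{-1/2}\,(U\circ F)\,\phi\;\kappa(B-x).$$
The map $\Psi_x$ is holomorphic. The function $u_x$ is continuous, lies in $W^{1,2}$, and has compact support, on which $|\Psi_x-\Psi|<r$. It vanishes identically for large $|x|$.

Integrate $|\nabla u_x|^2$ in $x$ and sum over the covering group. The mixed terms drop out, because $\int\kappa\nabla\kappa=0$ and $\sum_k(\phi\circ k)\nabla(\phi\circ k)=0$. Hence
$$\int dx\int_{\tilde G}|\nabla u_x|^2\le N_l^{-1}\int_\Gamma|\nabla(U\circ F)|^2+C_{\epsilon,r}N_l^{-1}\|\gamma\|^2+O(M^{-2}).$$
In the same way, with $a_r=a*\kappa^2$,
$$\int dx\int_{\tilde G}u_x^2\,(a\circ\Psi_x)\bigl((\Psi_x)_\zeta\bigr)=N_l^{-1}\int_\Gamma(U\circ F)^2\,(a_r\circ\Psi)(\Psi_\zeta-g_\zeta).$$
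By \eqref{E:almostholo} and \eqref{E:measureU}, the last expression is $\int\theta^2a_r\cdot W+O(\delta)+o(1)$. Note that $\theta^2W=T+\epsilon\theta^2I$. In view of \eqref{E:energyU}, the family $(\Psi_x,u_x)$ has the required properties after integration in $x$.

The integrands are continuous in $x$, so the $x$-integrals may be replaced by a finite Riemann sum. Absorb its coefficients into the functions $u_x$ and take the disjoint union of the copies of $\tilde G$. Restrict to a small neighborhood $\Sigma$ of the support of the resulting function $u$, and smooth $u$. We obtain a holomorphic map $(\tau,\Phi):\Sigma\to\C\times\Omega$.

It remains to make $\tau$ a local coordinate. Compact components carry no measure and can be discarded. On the others, a small holomorphic perturbation makes $\tau$ nonconstant. Logarithmic cutoffs at the finitely many critical points in $\supp u$ change $u$ arbitrarily little in $W^{1,2}$. We then delete the critical points of $\tau$.
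\end{proof}

\begin{remark}
Let $X$ be holomorphic and divergence free, and let $u\in\Cc(\Omega)$ with $|u|\le\chi$. As in \eqref{E:curveHardy}, the measure $u^2(1,X)\otimes\overline{(1,X)}\,dV$ has energy at most $4\int|Xu|^2$, where $Xu=\sum X_j\partial_ju$. So
$$\lcap_R(X,\chi)\le\int_\Omega\left(4R^2|Xu|^2+(\chi^2-u^2)|X|^2\right)dV.$$
This is the bound coming from the exact orbits of $X$.
\end{remark}

\subsection{From $(1,0)$-forms to K\"ahler metrics}

In the next two lemmata, $D\subset\C^n$ is a bounded, strictly pseudoconvex open set with smooth boundary, and all indices run from $1$ to $n$. For real $\psi$ put
$$\mathcal P_\psi(\xi)=H_\psi(\xi)-|\partial\psi(\xi)|^2 .$$
This form is concave in $\psi$.

We use the theorem of Caffarelli, Kohn, Nirenberg and Spruck \cite[Theorem~1.1]{CKNS}. If $k\in\mathcal C^\infty(\overline D\times\R)$ is positive and nondecreasing in the last variable, then the equation $\det H_\varphi=k(z,\varphi)$ has a strictly plurisubharmonic solution $\varphi\in\mathcal C^\infty(\overline D)$ with $\varphi=0$ on $bD$.

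\begin{lemma}\label{L:MA}
Let $\eta\in\mathcal C^\infty(\C^n,\C^n)$ with $\Theta_\eta>0$ on $\overline D$. Then there is a real $\psi\in\mathcal C^\infty(\C^n)$ with $\mathcal P_\psi>\frac1{5n}\Theta_\eta$ on $\overline D$.
\end{lemma}

\begin{proof}
Suppose not. By concavity and the Hahn--Banach theorem, there is a nonzero positive matrix measure $T_0$ on $\overline D$ with $\int\mathcal P_\psi\cdot T_0\le\frac1{5n}\int\Theta_\eta\cdot T_0$ for all $\psi$. Choose a smoothly bounded, strictly pseudoconvex $D_1\Supset D$ with $\Theta_\eta>0$ on $\overline{D_1}$. Let $T$ be a mollification of $T_0$ supported in $D_1$, and put $\mu=\Theta_\eta\cdot T\ge0$. If the mollifier is sufficiently concentrated, Jensen's inequality gives
\begin{equation}\label{E:contra}
\sup_\psi\int\mathcal P_\psi\cdot T\le\frac1{5n}\int\Theta_\eta\cdot T_0<\frac1{4n}\int\mu .
\end{equation}

For $0<\delta<1$ solve
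$$\det H_\varphi=\frac{\mu+\delta}{\delta-\varphi}\ \text{ on }D_1,\qquad\varphi=0\ \text{ on }bD_1 .$$
To apply the theorem above, extend $1/(\delta-t)$ from $t\le0$ to a smooth increasing function on $\R$. The extension plays no role, since $\varphi\le0$.

Let $S$ be the cofactor matrix of $H_\varphi$. It is positive, $\sum_k\dbar_kS_{jk}=0$, and $H_\varphi\cdot S=n\det H_\varphi$. Two integrations by parts yield
\begin{align}\label{E:cofactor}
\int\varphi^2\,\Theta_\eta\cdot S&=\int\Bigl(-4\re\sum S_{jk}\,\varphi\eta_j\,\dbar_k\varphi-\varphi^2S(\eta)\Bigr)\\
&\le4\int S(\partial\varphi)=4n\int(-\varphi)\det H_\varphi\le4n\int(\mu+\delta).\notag
\end{align}
The largest eigenvalue of $\Theta_\eta$ relative to $H_\varphi$ is at most the relative trace $\Theta_\eta\cdot S/\det H_\varphi$. Hence
$$\mu^2\le\mu\,\frac{\Theta_\eta\cdot S}{\det H_\varphi}\,(H_\varphi\cdot T)\le(\delta-\varphi)\,(\Theta_\eta\cdot S)\,(H_\varphi\cdot T).$$
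For $\psi=-\log(\delta-\varphi)$ we have $\mathcal P_\psi=H_\varphi/(\delta-\varphi)$. The Cauchy--Schwarz inequality and \eqref{E:cofactor} now give
\begin{equation}\label{E:CS}
\Bigl(\int\mu\,\frac{-\varphi}{\delta-\varphi}\Bigr)^2\le4n\int(\mu+\delta)\;\int\mathcal P_\psi\cdot T .
\end{equation}

Let $\mu\ge\mu_0>0$ on a ball $B(p,r)\Subset D_1$, and choose $c>0$ with $c^n(1+cr^2)<\mu_0$. Then $\varphi\le c(|z-p|^2-r^2)$ on this ball. Otherwise, at a positive maximum of the difference, we would have both $\det H_\varphi\le c^n$ and $\varphi>-cr^2$, which contradicts the equation. Thus $-\varphi/(\delta-\varphi)\to1$ on $\{\mu>0\}$ as $\delta\to0$. For small $\delta$, \eqref{E:CS} therefore contradicts \eqref{E:contra}.
\end{proof}

\begin{lemma}\label{L:parts}
Let $g=I+H_\varphi$, with $\varphi\in\mathcal C^\infty(\overline D)$ plurisubharmonic, and put $\|v\|_g^2=\int_Dg(v)\,dV$. Let $v\in\dom(\dbarstar)$ on $D$, and suppose that $\sigma=\sum g_{jk}v_j\,d\bar z_k$ satisfies $\dbar\sigma\in L^2(D)$. If $\eta\in\mathcal C^\infty(\overline D,\C^n)$ and $|\eta(\xi)|^2\le\Lambda^2g(\xi)$ for all $\xi$, then
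$$\Bigl|\int_D\sum_{j,k}\dbar_k\eta_j\,v_j\bar v_k+\int_D\eta(v)\,\overline{\dv v}\Bigr|\le\Lambda\,\|v\|_g\left(\|\dv v\|+\|\dbar\sigma\|\right).$$
\end{lemma}

\begin{proof}
If forms are measured with $g$ and $dV$, the adjoint of $\dbar$ sends $\sigma$ to $-\dv v$. By the density result in Section~\ref{SS:dbar}, we may therefore assume that $v$ is smooth on $\overline D$ and complex tangential along $bD$. Put $A_{jk}=\dbar_kv_j$. By the divergence theorem, the left side equals $|\int\sum\eta_jA_{jk}\bar v_k|$. This is at most $\Lambda\|v\|_g(\int|A|_g^2)^{1/2}$.

It remains to bound $\int|A|_g^2$. Identity \eqref{E:MKH} for $v$ says that $\int\sum A_{jk}\overline{A_{kj}}\le\|\dv v\|^2$. This integrand is unchanged by complex linear changes of coordinates. Since $\dbar_lg_{jk}$ is symmetric in $k$ and $l$, we have $\dbar\sigma=\sum g_{jk}A_{jl}\,d\bar z_l\wedge d\bar z_k$. In linear coordinates with $g=I$ at a given point,
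$$|A|_g^2=\sum_{j,k}A_{jk}\overline{A_{kj}}+\sum_{j<k}|A_{jk}-A_{kj}|^2=\sum_{j,k}A_{jk}\overline{A_{kj}}+|\dbar\sigma|_g^2 .$$
Finally, $|\dbar\sigma|_g\le|\dbar\sigma|$ because $g\ge I$.
\end{proof}

\subsection{Vector fields of small energy have small capacity}

\begin{proposition}\label{P:key}
Let $0<R\le L$ and $A\ge1$, and let $\chi$ be a weight of scale $L/A$. Let $Y\in\mathcal D_1(\Omega)$ be continuous and vanish outside a ball of radius $L$. Then
$$\lcap_R(Y/\chi,\chi)\le CA^2\Bigl(\frac RL\Bigr)^{1/4}\left(\|Y\|^2+L^2Q(Y)\right).$$
\end{proposition}

\begin{proof}
By Proposition~\ref{P:basic}(b), we may assume that $R=1\le L$, that $\|Y\|^2+L^2Q(Y)=1$, and that the ball is $B(0,L)$. There is a smooth field $Y_0$, compactly supported in $\Omega\cap B(0,2L)$, with $\|Y-Y_0\|\le1/L$ and $\|\dv Y_0\|\le2/L$. Choose a smoothly bounded, strictly pseudoconvex $D$ with $\supp Y_0\subset D\Subset\Omega\cap B(0,2L)$. Then $\int_{\Omega\setminus D}|Y|^2\le L^{-2}$.

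Let $\mathcal M$ be the set of positive matrix measures $T=(T_{jk})_{0\le j,k\le n}$ on $\overline D$ with
$$T_{00}\le\chi^2dV,\qquad\sum_{j\ge1}T_{jj}(\overline D)\le1 .$$
It is convex and weakly compact. Put
$$\Delta(T)=\sum_{j\ge1}\Bigl(T_{jj}(\overline D)-2\re\int\chi^{-1}\overline{Y_j}\,dT_{j0}\Bigr)+\|Y\|^2 .$$
If $T\in\mathcal M$ has finite energy, Proposition~\ref{P:curves} provides a $\chi$-flow with $\mathfrak e\le E(T)$ and $\mathfrak d(Y/\chi)=\Delta(T)$. Hence
$$\lcap_1(Y/\chi,\chi)\le\inf_{T\in\mathcal M}\sup_\eta\mathcal G(T,\eta),\qquad\mathcal G(T,\eta)=\int\Theta_\eta\cdot T+\Delta(T).$$
The function $\mathcal G$ is affine and continuous in $T$, and concave in $\eta$. By the minimax theorem \cite{Fan}, the infimum and the supremum may be interchanged. So fix $\eta=(\eta_0,\eta')$. We have to find $T\in\mathcal M$ with $\mathcal G(T,\eta)\le CA^2L^{-1/4}$.

\smallskip
\emph{Step 1: a metric adapted to $\eta$.} Suppose $\Theta_{\eta'}(\xi)\le-2$ at some $p\in\overline D$, for a unit vector $\xi$. Then the point mass $T=(0,\xi)\otimes\overline{(0,\xi)}\,\delta_p$ gives $\mathcal G(T,\eta)\le0$. We may thus assume $\Theta_{\eta'}>-2I$ on $\overline D$. Put $\eta''=\bar z/(4L^2)$. On $\overline D$ and for $\xi\ne0$,
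$$\Theta_{\eta'/2}(\xi)=\tfrac12\Theta_{\eta'}(\xi)+\tfrac14|\eta'(\xi)|^2>-|\xi|^2+\tfrac14|\eta'(\xi)|^2,\qquad\Theta_{\eta''}(\xi)\ge\frac{|\xi|^2}{4L^2}.$$
So $|\xi|^2+|\eta'(\xi)|^2<4\Theta_{\eta'/2}(\xi)+20L^2\Theta_{\eta''}(\xi)$. By concavity, the right side is at most $(4+20L^2)\Theta_{\tilde\eta}(\xi)$, for a convex combination $\tilde\eta$ of $\eta'/2$ and $\eta''$. Lemma~\ref{L:MA}, applied to $\tilde\eta$, yields a smooth $\psi$ with
\begin{equation}\label{E:psi}
|\partial\psi(\xi)|^2\le H_\psi(\xi),\qquad|\eta'(\xi)|^2\le CL^2H_\psi(\xi)\qquad\text{on }\overline D .
\end{equation}

\smallskip
\emph{Step 2: correction of $Y$.} In this step and the next, norms are taken on $D$. For $s\ge0$ let $g_s=I+sH_\psi$. Let $v_s\in\dom(\dbarstar)$ minimize
$$\|v-Y\|^2+s\int_DH_\psi(v)+L^{3/2}\|\dv v\|^2,$$
and let $\mathcal F(s)$ be the minimum. Let $\sigma_s$ be the form associated to $v_s$ and $g_s$ as in Lemma~\ref{L:parts}. The Euler--Lagrange equation is
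$$(\sigma_s-Y,w)+L^{3/2}(\dv v_s,\dv w)=0\qquad\forall\;w\in\dom(\dbarstar).$$
It shows that $\sigma_s-Y=L^{3/2}\dbar(\dv v_s)$ as distributions, so $\dbar\sigma_s=\dbar Y$. Taking $w=v_s$ gives $\|v_s\|_{g_s}^2+L^{3/2}\|\dv v_s\|^2\le\|v_s\|$. Therefore
\begin{equation}\label{E:apriori}
\|v_s\|\le\|v_s\|_{g_s}\le1,\qquad\|\dv v_s\|\le L^{-3/4},\qquad\|\dbar\sigma_s\|\le L^{-1}.
\end{equation}
By \eqref{E:psi}, Lemma~\ref{L:parts} applies to $\partial\psi$ with $\Lambda=s^{-1/2}$. It gives
$$\int_DH_\psi(v_s)\le s^{-1/2}\left(2\|\dv v_s\|+\|\dbar\sigma_s\|\right)\le3s^{-1/2}L^{-3/4}.$$
The function $\mathcal F$ is concave and nondecreasing, and $\mathcal F(t)\le\mathcal F(s)+(t-s)\int H_\psi(v_s)$. Hence it is continuous at $0$, and $\mathcal F'(s)\le3s^{-1/2}L^{-3/4}$ almost everywhere. Comparison with $Y_0$ gives $\mathcal F(0)\le L^{-2}+4L^{-1/2}$. Thus $v=v_L$ satisfies
\begin{equation}\label{E:close}
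\|v-Y\|^2\le\mathcal F(L)\le11L^{-1/4}.
\end{equation}

\smallskip
\emph{Step 3: the measure.} Take $T=(\chi,v)\otimes\overline{(\chi,v)}\,dV$ on $D$. It lies in $\mathcal M$ by \eqref{E:apriori}, and $\Delta(T)\le12L^{-1/4}$ by \eqref{E:close}. Put $h=\chi\eta_0+\eta'(v)$ and $y=\sum v_k\partial_k\log\chi$, so that $\|y\|\le A/L$. Since $v\in\dom(\dbarstar)$,
$$\int_D\chi\sum_k\dbar_k\eta_0\,\bar v_k=-\int_D\chi\eta_0\,\overline{(\dv v+y)} .$$
By \eqref{E:psi}, Lemma~\ref{L:parts} applies to $\eta'$ and $g_L$ with $\Lambda=CL^{1/2}$. In particular $\|\eta'(v)\|\le CL^{1/2}$. With \eqref{E:apriori} we obtain
\begin{align*}
\int\Theta_\eta\cdot T&\le-2\re\,(h,\dv v+y)-\|h\|^2+2\re\,(\eta'(v),y)+CL^{1/2}L^{-3/4}\\
&\le\|\dv v+y\|^2+CAL^{-1/2}+CL^{-1/4}\le CA^2L^{-1/4}.
\end{align*}
So $\mathcal G(T,\eta)\le CA^2L^{-1/4}$, as required.
\end{proof}

\subsection{Passing to holomorphic coefficients}

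\begin{proposition}\label{P:holo}
Let $0<\epsilon<1/(n+2)$, $t>0$ and $R=\epsilon^{24}/t$. Let $\beta\in\mathcal D_q(\Omega)$ be nonzero and smooth in $\Omega$, with $Q(\beta)\le t^2\|\beta\|^2$. Then there are a bounded weight $\chi$ of scale $R$ and a form $f\in\mathcal O_q(\Omega)$ such that
$$\|\chi(f-\beta)\|\le C\epsilon\|\chi\beta\|,\qquad\lcap_R(\beta,\chi)\le C\epsilon^2\|\chi\beta\|^2 .$$
\end{proposition}

\begin{proof}
Put $e=|\nbar\beta|^2+\sum'|\dv\beta_K|^2$. By Lemma~\ref{L:MKH}, $\int e\le Ct^2\|\beta\|^2$. For $a\in\C^n$ let
$$w_a(z)=1+t^2\epsilon^{-2}|z-a|^2,\qquad\chi_a=w_a^{-n-2}.$$
The integrals of $\chi_a^2w_a^2$ and of $\chi_a^2$ with respect to $a$ are finite and independent of $z$. Their ratio depends only on $n$. By Fubini's theorem there is an $a$ such that $\chi=\chi_a$ and $w=w_a$ satisfy
\begin{equation}\label{E:goodpoint}
\int_\Omega\chi^2w^2\left(|\beta|^2+t^{-2}e\right)\le C\|\chi\beta\|^2 .
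\end{equation}
Since $|\nabla\log\chi|\le(n+2)t/\epsilon\le1/R$, the weight $\chi$ has scale $R$.

H\"ormander's theorem \cite[Theorem~4.4.2]{Hor90} solves $\dbar h=\gamma$, for closed $\gamma$ and plurisubharmonic $\varphi$ on a pseudoconvex open set, with $\int|h|^2e^{-\varphi}(1+|z|^2)^{-2}\le\int|\gamma|^2e^{-\varphi}$. Apply it in the variable $t(z-a)/\epsilon$, with $\varphi=(2n+2)\log w$. We obtain $h_J$ with $\dbar h_J=\dbar\beta_J$ and
$$\int\chi^2|h_J|^2\le\epsilon^2t^{-2}\int\chi^2w^2|\dbar\beta_J|^2 .$$
The functions $f_J=\beta_J-h_J$ are holomorphic, and \eqref{E:goodpoint} gives the first claim.

Let $L=2/t$. Choose a cutoff function $\zeta\in\Cc(B(a,L))$ with $\zeta=1$ on $B(a,1/t)$ and $|\nabla\zeta|\le2t$. Outside $B(a,1/t)$ we have $w\ge\epsilon^{-2}$. So \eqref{E:goodpoint} gives $\|\chi(1-\zeta)\beta\|\le C\epsilon^2\|\chi\beta\|$. It also shows that each field $Y=\zeta\chi\beta_K$ satisfies
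$$\|Y\|^2+L^2Q(Y)\le C\epsilon^{-2}\|\chi\beta\|^2 .$$
Proposition~\ref{P:key}, with $A=2(n+2)/\epsilon$, yields
$$\lcap_R(\zeta\beta,\chi)\le C\epsilon^{-2}\,\epsilon^{6}\,\epsilon^{-2}\|\chi\beta\|^2 .$$
The second claim now follows from Proposition~\ref{P:basic}(a).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T:main}]
Let $t>\sqrt{\lambda_q}$. The spectral subspace of $\Box_q$ for $[0,t^2]$ contains some $\beta\ne0$. This form is smooth in $\Omega$ by interior elliptic regularity, and $Q(\beta)\le t^2\|\beta\|^2$. Let $\epsilon$ be small, depending on $n$, and put $R=\epsilon^{24}/t$. Propositions~\ref{P:holo} and~\ref{P:basic}(a) give a weight $\chi$ of scale $R$ and a nonzero $f\in\mathcal O_q(\Omega)$ with
\begin{equation}\label{E:final}
\lcap_R(f,\chi)\le C\epsilon^2\|\chi f\|^2<\infty .
\end{equation}

If (1) fails, then $\lambda_q=0$ by Proposition~\ref{P:gap}, so $t>0$ is arbitrary. Then \eqref{E:final} can be achieved for every $R$ and every small $\epsilon$, and (2) fails.

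In general, fix $\epsilon=\epsilon(n)$ with $C\epsilon^2<\frac12$. Then $\rho_q(\Omega)\ge\epsilon^{24}/t$ for all $t>\sqrt{\lambda_q}$. Hence $\rho_q(\Omega)\ge\epsilon^{24}\mathfrak C_q(\Omega)$, which is the second half of \eqref{E:twosided}.
\end{proof}

\section{Proof of Theorem \ref{T:compact}}\label{S:compact}

Let $\Omega$ be bounded. Then $\lambda_q>0$ by H\"ormander's theorem, and $N_q$ is compact iff $\mathcal D_q(\Omega)$ embeds compactly in $L^2$; see \cite[Chapters~2 and~4]{Str10}. For sequences of holomorphic functions that are bounded in $L^2$, weak convergence and locally uniform convergence agree.

\begin{proof}[Proof of ``(1)$\Rightarrow$(2)'' and ``(2)$\Rightarrow$(3)'']
Put $\alpha_k=\chi_kf_k$. The forms $\alpha_k-P\alpha_k$ tend weakly to $0$, and they are bounded in $\mathcal D_q(\Omega)$ by \eqref{E:rest}. So they tend to $0$ in norm, and $\|P\alpha_k\|\to1$. Also $\|\dbarstar N_q\alpha_k\|^2\le(N_q\alpha_k,\alpha_k)\to0$. Now \eqref{E:test} gives (2). For $q=1$, statement (3) is the case $\chi_k=1$, since $\lcap_R(X,1)\le\|X\|^2$.
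\end{proof}

\begin{proof}[Proof of ``(2)$\Rightarrow$(1)'' and ``(3)$\Rightarrow$(1)'']
Suppose $N_q$ is not compact. For some $t>0$, the spectral subspace of $\Box_q$ for $[0,t^2]$ then contains an orthonormal sequence $\beta_k$. Fix a small $\epsilon$, and let $R$, $\chi_k$ and $f_k$ be given by Proposition~\ref{P:holo}. By Proposition~\ref{P:basic}(b) we may normalize $\chi_k(0)=1$. On $\Omega$, the weights are then uniformly Lipschitz and bounded above and below by positive constants. In particular, the $f_k$ are bounded in $L^2$.

Pass to a subsequence such that $\chi_k\to\chi$ uniformly on $\Omega$, $\|\chi_k\beta_k\|\to b>0$, and $f_k\to f\in\mathcal O_q(\Omega)$ weakly. Since $\chi_k(f_k-\beta_k)\to\chi f$ weakly, we have $\|\chi f\|\le C\epsilon b$. Replace $f_k$ by $f_k-f$. Then $f_k\to0$ weakly and, for large $k$,
\begin{equation}\label{E:near}
\|\chi_k(f_k-\beta_k)\|\le C\epsilon\|\chi_k\beta_k\| .
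\end{equation}
As before, $\lcap_R(f_k,\chi_k)\le C\epsilon^2\|\chi_kf_k\|^2$, and $\|\chi_kf_k\|$ stays away from $0$. For small $\epsilon$, the weights $\chi_k/\|\chi_kf_k\|$ and the forms $f_k$ violate (2).

Now let $q=1$ and put $X_k=f_k/\|f_k\|$. These fields tend weakly to $0$. By \eqref{E:near},
$$\re\,(f_k,\chi_k^2\beta_k)\ge\tfrac12\|\chi_k\beta_k\|^2 .$$
Let $Y_k$ be the orthogonal projection of $X_k$ onto the line spanned by $\chi_k^2\beta_k$. Then $\|X_k-Y_k\|\le1-c$ for some $c>0$ independent of $k$. The fields $Y_k$ are continuous and bounded in $\mathcal D_1(\Omega)$. Apply Proposition~\ref{P:key} with the weight $1$ and a ball containing $\Omega$. It shows that $\lcap_r(Y_k,1)\to0$ as $r\to0$, uniformly in $k$. For small $r$ and all large $k$, Proposition~\ref{P:basic}(a) gives $\lcap_r(X_k,1)^{1/2}\le1-c/2$. So (3) fails as well.
\end{proof}

\end{document}
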